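# Hopf rigidity for magnetic flows on tori with arbitrary metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetic Hopf theorem of Assenza, Marshall Reber and Terek gives rigidity on a torus when the total scalar curvature is nonnegative. We remove this curvature assumption, in every dimension, at every speed above the Mañé critical value and at almost every other speed. At these speeds, a magnetic flow on $\mathbb T^n$ without conjugate points has zero magnetic field and flat metric. This proves Bialy's conjecture outside a compact null set of speeds, and it classifies Randers tori without conjugate points. The main tool is a bound, valid at every speed, on the Liouville measure of the action-minimizing orbits.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $\sigma$ be a closed 2-form on $M$. Define $\Omega$ by $\sigma(v,w)=\langle v,\Omega w\rangle$. A magnetic geodesic of speed $s>0$, reparametrized by arc length, solves
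$$\nabla_t\dot\gamma=s^{-1}\Omega\dot\gamma .$$
We call these unit-speed curves *$s$-orbits*. They define a flow $\varphi_t$ on $SM$, with generator $X$, which preserves the Liouville probability measure $\mu$. Replacing $\sigma$ by $\sigma/s$ reduces any statement about a single speed to the case $s=1$.

A *normal Jacobi field* $J$ is the variation field of a family of $s$-orbits, and $J^\perp$ is its component orthogonal to $\dot\gamma$. As in [AMT], the speed $s$ is *without conjugate points* if $J(0)=0$ and $J^\perp(T)=0$, with $T\ne0$, force $J=0$. Let $\mathcal N\subset(0,\infty)$ be the set of such speeds.

Let $\tilde\sigma$ be the lift of $\sigma$ to the universal cover $\tilde M$. The Mañé critical value is
$$s_0=\inf\{\sup|\theta| : d\theta=\tilde\sigma\}\in[0,\infty].$$
We call $(g,\sigma)$ *trivial* if $g$ is flat and $\sigma=0$.

### Previous results

Extending theorems of E. Hopf and Green, Assenza, Marshall Reber and Terek [AMT, Theorem A] proved that the total magnetic Ricci curvature is nonpositive for $s\in\mathcal N$. It vanishes only for magnetically flat systems. Integrated over the fibres, their inequality reads
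$$\int_M\Big(s^2\,\mathrm{scal}+\tfrac{n+2}{4}\,|\Omega|_{HS}^2\Big)\,d\mathrm{vol}\le0. \tag{1}$$
On a torus, their theorem forces triviality when $\int\mathrm{scal}\ge0$, in particular when $n=2$. For $n\ge3$ the total scalar curvature can be negative, and then (1) only excludes small speeds.

Burago and Ivanov [BI] proved that Riemannian tori without conjugate points are flat. Bialy [Bi] proved that $\mathcal N=\emptyset$ for nontrivial magnetic systems on conformally flat tori. He conjectured the same for all metrics on $\mathbb T^n$, and this problem is restated in [AMT].

For exact $\sigma$, Contreras [Co] showed that almost every $s<s_0$ has conjugate points. This says nothing about $s>s_0$. More recent work refines (1) by an entropy term [GG] and bounds the Lorentz force on surfaces [GR]. To my knowledge, Bialy's conjecture has remained open for general metrics even when $s>s_0$.

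### New results

Consider two conditions on a speed $s$.

* **(F)** There is a constant $C$ such that $|J^\perp(t)|\le C|J^\perp(T)|$ for all normal Jacobi fields with $J(0)=0$ and all $0\le t\le T$. This holds with $C=1$ when there are no focal points, for instance when the magnetic sectional curvature is nonpositive [AMT, proof of Proposition 3.2].
* **(S)** The level is stable: some 1-form $\eta$ on $SM$ satisfies $\eta(X)>0$ and $\iota_Xd\eta=0$. This includes levels of contact type.

**Theorem 1.** *Let $(g,\sigma)$ be any nontrivial magnetic system on $\mathbb T^n$. Then there are conjugate points:*

1. *at every speed $s>s_0$;*
2. *at every speed outside a compact subset of $(0,\infty)$ of Lebesgue measure zero;*
3. *at every speed satisfying (F) or (S).*

No assumption is made on $g$ or on the cohomology class of $\sigma$. The case $\sigma=0$ is the Burago–Ivanov theorem, which our proof does not use.

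The proof has two parts. When $\tilde\sigma=d\theta$, the *action* of a curve $c$ in $\tilde M$ is
$$A_s(c)=s\,\mathrm{length}(c)+\int_c\theta .$$
Its extremals are the $s$-orbits. A segment is *minimizing* if it minimizes $A_s$ among all curves in $\tilde M$ with the same endpoints. This does not depend on the choice of $\theta$. Let $\mathcal M_s\subset SM$ be the closed set of vectors $v$ such that $\gamma_v|_{[0,T]}$ lifts to a minimizing segment for every $T>0$.

All $L^2$ norms on $M$ refer to the normalized volume $dx$. For exact $\sigma$, put $\|\sigma\|_{-1}=\min\{\|\theta\|_{L^2}:d\theta=\sigma\}$.

**Theorem 2.** *Let $M^n$ be closed and aspherical, with $\pi_1M\cong\mathbb Z^n$, and let $s>0$ be arbitrary. If $\mathcal M_s\neq\emptyset$, then $\sigma$ is exact, $\|\sigma\|_{-1}\le s$, and*
$$\mu(\mathcal M_s)\le 1-\frac{\|\sigma\|_{-1}^2}{4s^2}.$$
*Moreover, $\mu(\mathcal M_s)=1$ if and only if $(g,\sigma)$ is trivial.*

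**Theorem 3.** *Let $M$ be any closed manifold, and assume that $\tilde\sigma$ is exact. There is a null set $Z\subset(0,\infty)$, containing no $s>s_0$, with the following property. If $s\in\mathcal N$, and either $s\notin Z$ or $s$ satisfies (F) or (S), then every segment of every $s$-orbit in $\tilde M$ is minimizing.*

General Finsler tori without conjugate points are very flexible [Ch]. Randers tori are not.

**Corollary 4.** *A Randers metric $|v|_g+\beta(v)$ on $\mathbb T^n$ has no conjugate points if and only if $g$ is flat and $\beta$ is closed.*

**Corollary 5.** *Let $M$ be closed and aspherical, with virtually solvable fundamental group. A nontrivial magnetic system on $M$ has conjugate points at every $s>s_0$ and at almost every $s$.*

**What is not proved.** I do not show that the null set in Theorem 1 is empty, so Bialy's conjecture is not settled at every speed $s\le s_0$. By Theorem 2, what remains is exactly to show that absence of conjugate points makes the orbits minimizing. This is closely related to Mañé's question, discussed in [Co], whether every subcritical level has conjugate points.

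**Sources of ideas.** Estimating rotation vectors in $L^2$ goes back to [CF] and [BI]. We use the Hodge inner product in place of the extremal ellipsoid and the Busemann functions of [BI]. Related comparisons with $L^2$ norms appear in [BK] and [Pa]. Section 3 adapts Struwe's monotonicity argument [St], as used in [Co] and [Me]. Magnetic Cartan–Hadamard theorems in the Kähler setting are due to Adachi [Ad].

## 2. The measure of the minimizing orbits

We prove Theorem 2. Take $s=1$, write $A=A_1$, and assume $\mathcal M=\mathcal M_1\ne\emptyset$.

### Step 1. The form $\sigma$ is exact

Every loop in $\tilde M$ has nonnegative action. Otherwise, a detour running many times around a negative loop would show that no segment is minimizing.

Let $f:\mathbb T^2\to M$ be smooth, with lift $\tilde f:\mathbb R^2\to\tilde M$. The two orientations of the loop $\tilde f(\partial[0,j]^2)$ have actions $\pm j^2\int f^*\sigma+O(j)$. Hence $\int f^*\sigma=0$. Since $M$ is homotopy equivalent to $\mathbb T^n$, such tori span $H_2(M;\mathbb R)$. So $\sigma$ is exact.

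Let $\theta$ be the primitive of $\sigma$ on $M$ of least $L^2$ norm, and put $\varepsilon=\|\theta\|_{L^2}$. By Hodge theory, $\theta$ is smooth, co-closed and orthogonal to the harmonic forms. We use its lift to define $A$.

### Step 2. The asymptotic action

Let $\omega_1,\dots,\omega_n$ be an $L^2$-orthonormal basis of the harmonic 1-forms. Fix $o\in\tilde M$, and define $\alpha:\tilde M\to\mathbb R^n$ by $\alpha(o)=0$ and $d\alpha=(\omega_1,\dots,\omega_n)$. The periods identify the deck group with a lattice $\Gamma\subset\mathbb R^n$, so that $\alpha(hx)=\alpha(x)+h$. By cocompactness,
$$d(x,y)\le C(1+|\alpha(x)-\alpha(y)|).$$

Let $\Phi(x,y)$ be the infimum of $A$ over curves from $x$ to $y$. It is $\Gamma$-invariant and satisfies the triangle inequality. Since $\theta$ is bounded and loops have nonnegative action, $|\Phi(x,y)|\le C\,d(x,y)$. In particular, $\Phi$ is Lipschitz.

Thus $h\mapsto\Phi(o,ho)$ is subadditive and Lipschitz on $\Gamma$. The limit
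$$B(h)=\lim_{j\to\infty}\frac{\Phi(o,(jh)o)}{j}$$
exists, and it extends to a positively homogeneous, convex, Lipschitz function $B$ on $\mathbb R^n$. For fixed $x\in\tilde M$ and $T\to\infty$,
$$\frac{\alpha(y_T)}T\to p\quad\Longrightarrow\quad\frac{\Phi(x,y_T)}T\to B(p). \tag{2}$$
To see this, take $h\in\Gamma$ and $k\in\mathbb N$, and compare $y_T$ with $(\lfloor T/k\rfloor h)o$. This gives
$$\limsup_{T\to\infty}|\Phi(x,y_T)/T-B(h/k)|\le C|p-h/k|.$$
Now let $h/k\to p$.

### Step 3. An upper bound for $B$

We claim that $\varepsilon\le1$ and
$$B(p)\le\sqrt{1-\varepsilon^2}\,|p|\qquad\text{for all }p\in\mathbb R^n. \tag{3}$$

For $t\ge0$, let $W$ be the vector field dual to $\sum_ip_i\omega_i-t\theta$. It is divergence-free, so its flow preserves $dx$. Let $r(x)\in\mathbb R^n$ and $e(x)\in\mathbb R$ be the Birkhoff averages along this flow of $(\omega_i(W))_i$ and $|W|+\theta(W)$, respectively.

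The flow lines of $W$ are competitors in the definition of $\Phi$. So (2) gives $B(r(x))\le e(x)$ for almost every $x$. By orthogonality,
$$\int r\,dx=p,\qquad\int\theta(W)\,dx=-t\varepsilon^2,\qquad\|W\|_{L^2}^2=|p|^2+t^2\varepsilon^2.$$
The Jensen and Cauchy–Schwarz inequalities now give
$$B(p)\le\int B(r)\,dx\le\int\big(|W|+\theta(W)\big)\,dx\le\sqrt{|p|^2+t^2\varepsilon^2}-t\varepsilon^2 .$$

Taking $p=0$ and $t=1$ shows that $\varepsilon\le1$. If $\varepsilon<1$, the choice $t=|p|/\sqrt{1-\varepsilon^2}$ gives (3). If $\varepsilon=1$, let $t\to\infty$.

### Step 4. Averaging along the magnetic flow

Regard a 1-form $\zeta$ as a function on $SM$. Then
$$\int\zeta\,d\mu=0,\qquad\int\zeta^2\,d\mu=\tfrac1n\|\zeta\|_{L^2}^2 .$$
Let $\bar\zeta$ be its Birkhoff average along $\varphi_t$. This is the orthogonal projection of $\zeta$ onto the invariant functions in $L^2(\mu)$. With $\rho=(\bar\omega_1,\dots,\bar\omega_n)$, we obtain
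$$\int|\rho|^2d\mu\le\sum_i\int\omega_i^2\,d\mu=1,\qquad\int\bar\theta\,d\mu=0,\qquad\int\bar\theta^2d\mu\le\frac{\varepsilon^2}n. \tag{4}$$

For $v\in\mathcal M$, the action of the lifted segment $\gamma_v|_{[0,T]}$ equals the value of $\Phi$ at its endpoints. Divide by $T$ and apply (2) and (3):
$$1+\bar\theta=B(\rho)\le\sqrt{1-\varepsilon^2}\,|\rho|\qquad\text{a.e. on }\mathcal M. \tag{5}$$

Put $m=\mu(\mathcal M)$ and $q=1-m$. We must show that $q\ge\varepsilon^2/4$, and we may assume $m>0$. By (4),
$$\Big|\int_{\mathcal M}\bar\theta\,d\mu\Big|=\Big|\int(1_{\mathcal M}-m)\,\bar\theta\,d\mu\Big|\le\varepsilon\sqrt{mq/n},\qquad\int_{\mathcal M}|\rho|\,d\mu\le\sqrt m .$$
Integrating (5) over $\mathcal M$ and dividing by $\sqrt m$ therefore gives
$$\sqrt{1-q}-\sqrt{1-\varepsilon^2}\le\varepsilon\sqrt{q/n}.$$
Suppose that $q<\varepsilon^2/4$. Then the left side is at least $(\varepsilon^2-q)/2>3\varepsilon^2/8$. Since $n\ge2$, the right side is less than $\varepsilon^2/(2\sqrt2)<3\varepsilon^2/8$. This contradiction proves the inequality in Theorem 2.

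### Step 5. Rigidity

Suppose that $m=1$. Then $\varepsilon=0$, so $\sigma=0$ and $\varphi_t$ is the geodesic flow. By (5), $|\rho|\ge1$ almost everywhere. Hence the first inequality in (4) is an equality, and $\bar\omega_i=\omega_i$ in $L^2(\mu)$ for each $i$.

Each $\omega_i$ is thus a first integral of the geodesic flow, that is, $(\nabla_v\omega_i)(v)=0$ for all $v$. Since $\omega_i$ is closed, $\nabla\omega_i$ is symmetric, so $\nabla\omega_i=0$. The $\omega_i$ form a parallel coframe, and $g$ is flat.

Conversely, in a trivial system all lifted orbits are Euclidean lines, so they are minimizing. ∎

## 3. Minimality above $s_0$ and at almost every speed

In this section we construct $Z$ and prove Theorem 3 for $s\notin Z$.

Fix a primitive $\theta$ of $\tilde\sigma$ and points $x\ne y$ in $\tilde M$. Let $\mathcal P=\mathcal P(x,y)$ be the Hilbert manifold of $H^1$ paths $c:[0,1]\to\tilde M$ from $x$ to $y$, with the metric $\|V\|^2=\int|\nabla_tV|^2$. It is complete, separable and path connected. Put
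$$\ell(c)=\Big(\int_0^1|\dot c|^2\Big)^{1/2},\qquad S_s(c)=s\,\ell(c)+\int_c\theta .$$
The function $\ell\ge d(x,y)>0$ is smooth and 1-Lipschitz. We have $S_s\ge A_s$, with equality on paths of constant speed. The differential is
$$dS_s(c)V=\frac s{\ell(c)}\int\langle\dot c,\nabla_tV\rangle+\int\langle\Omega\dot c,V\rangle. \tag{6}$$
So the critical points are the linearly reparametrized $s$-orbits from $x$ to $y$.

**Lemma 6.** *If $\ell(c_j)$ is bounded and $\|dS_s(c_j)\|\to0$, then $(c_j)$ has a convergent subsequence.*

*Proof.* The paths stay in a compact region, which we embed isometrically in a Euclidean space. After passing to a subsequence, $c_j\to c$ uniformly and weakly in $H^1$.

Let $V_j(t)$ be the orthogonal projection of $c_j(t)-c(t)$ onto $T_{c_j(t)}\tilde M$. The fields $V_j$ are bounded in $H^1$ and tend to zero uniformly. Inserting them in (6) gives $\int\langle\dot c_j,\dot c_j-\dot c\rangle\to0$. Hence $c_j\to c$ strongly in $H^1$. ∎

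**Lemma 7.** *If $s\in\mathcal N$, then the Hessian of $S_s$ is coercive at every critical point $c$. Consequently, $c$ has arbitrarily small open neighbourhoods $U$ such that $S_s\ge S_s(c)$ on $U$ and $\inf_{\partial U}S_s>S_s(c)$.*

*Proof.* Take $s=1$, and parametrize the critical point as a unit-speed curve $\gamma:[0,T]\to\tilde M$. For $0<\tau\le T$, let $Q_\tau$ be the Hessian at $\gamma|_{[0,\tau]}$ with fixed endpoints. Primes denote covariant derivatives. Linearizing (6) gives $Q_\tau(V,W)=\int_0^\tau\langle LV,W\rangle$, where
$$LV=-V''-R(V,\dot\gamma)\dot\gamma+(\nabla_V\Omega)\dot\gamma+\Omega V'+a\,\Omega\dot\gamma,$$
$$a=\frac1\tau\int_0^\tau\langle V',\dot\gamma\rangle=-\frac1\tau\int_0^\tau\langle V,\Omega\dot\gamma\rangle .$$

We first show that $Q_\tau$ has trivial kernel. Suppose that $LV=0$ and $V(0)=V(\tau)=0$. Since $\Omega$ and $\nabla_V\Omega$ are skew, $\langle V',\dot\gamma\rangle$ has zero derivative, so it equals $a$.

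Set $J=V-at\dot\gamma$. Substitution shows that
$$J''+R(J,\dot\gamma)\dot\gamma=(\nabla_J\Omega)\dot\gamma+\Omega J',\qquad\langle J',\dot\gamma\rangle=0 .$$
So $J$ is a normal Jacobi field with $J(0)=0$ and $J(\tau)=-a\tau\dot\gamma(\tau)$. As there are no conjugate points, $J=0$. Hence $a=0$ and $V=0$.

Now use a parallel frame and rescale $[0,\tau]$ to $[0,1]$. The form $\tau Q_\tau$ is then represented on $H_0^1([0,1],\mathbb R^n)$ by an operator $I+\mathcal K_\tau$. Here $\mathcal K_\tau$ is compact and self-adjoint, depends norm-continuously on $\tau$, and tends to $0$ as $\tau\to0$.

Each $I+\mathcal K_\tau$ is injective, hence invertible. The bottom of its spectrum is therefore continuous in $\tau$, never zero, and positive for small $\tau$. So it is positive at $\tau=T$. The last assertion follows from Taylor's formula. ∎

For $c_0,c_1\in\mathcal P$, define
$$b(s)=b_{c_0,c_1}(s)=\inf_h\ \max_{c\in h}S_s(c),$$
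where $h$ ranges over continuous paths in $\mathcal P$ from $c_0$ to $c_1$. The function $b$ is finite and nondecreasing.

**Lemma 8.** *Suppose that $s\in\mathcal N$ and*
$$\liminf_{\delta\downarrow0}\frac{b(s+\delta)-b(s)}\delta<\infty. \tag{7}$$
*Then $b(s)=\max\{S_s(c_0),S_s(c_1)\}$.*

*Proof.* Suppose instead that $b=b(s)$ exceeds this maximum. By (7), there are $D>0$, numbers $\delta_j\downarrow0$, and paths $h_j$ from $c_0$ to $c_1$ on which
$$S_s+\delta_j\ell=S_{s+\delta_j}\le b+D\delta_j .$$
Thus $S_s\le b+D\delta_j$ on $h_j$, and every point of $h_j$ with $S_s\ge b$ has $\ell\le D$.

Let $\psi_t$ be the flow of
$$Y=-\nabla S_s/(1+\|\nabla S_s\|^2)^{1/2}.$$
It is complete because $\|Y\|\le1$, and it satisfies $dS_s(Y)\le-\|Y\|^2$.

Form a new path $h_j'$ from $c_0$ to $c_1$ as follows. Follow the flow from $c_0$ to $\psi_1c_0$, then follow $\psi_1h_j$, then follow the flow backwards from $\psi_1c_1$ to $c_1$. On $h_j'$ we still have $S_s\le b+D\delta_j$.

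By the definition of $b$, some point of $h_j'$ has $S_s\ge b$. It must lie on the middle piece, so it has the form $\psi_1z_j$ with $z_j\in h_j$. For $0\le t\le1$ we then have
$$b\le S_s(\psi_tz_j)\le b+D\delta_j,\qquad\ell(\psi_tz_j)\le D+1,$$
and also $\int_0^1\|Y(\psi_tz_j)\|^2dt\le D\delta_j$.

These flow segments have lengths tending to zero, and they contain points at which $\|dS_s\|\to0$. By Lemma 6, a subsequence of $\psi_1z_j$ converges to a critical point $c_*$ with $S_s(c_*)=b$.

Choose a neighbourhood $U$ of $c_*$ as in Lemma 7, with $c_0\notin U$. For large $j$ in the subsequence, $h_j'$ meets $U$ and hence meets $\partial U$. This contradicts $\inf_{\partial U}S_s>b$. ∎

**The set $Z$.** Choose a countable dense set $\mathcal D\subset\tilde M\times\tilde M$ of pairs of distinct points. For each $(x,y)\in\mathcal D$, choose a countable dense set $\mathcal P_0(x,y)\subset\mathcal P(x,y)$. Let $Z$ be the set of speeds at which (7) fails for some $(x,y)\in\mathcal D$ and some $c_0,c_1\in\mathcal P_0(x,y)$. Monotone functions are differentiable almost everywhere, so $Z$ is null.

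Now let $s>s_0$. Changing $\theta$ only adds a constant, independent of $s$, to $S_s$ on each $\mathcal P(x,y)$. We may therefore assume that $|\theta|\le s_1<s$. Then $S_s\ge(s-s_1)\ell$, and so
$$S_{s+\delta}\le\Big(1+\frac{\delta}{s-s_1}\Big)S_s .$$
This implies (7). Hence $s\notin Z$.

**Proof of Theorem 3 for $s\in\mathcal N\setminus Z$.** Suppose that some orbit segment $\gamma_v|_{[0,T]}$ is not minimizing. This is an open condition on $(v,T)$. Since there are no conjugate points, the map
$$S\tilde M\times(0,\infty)\to\tilde M\times\tilde M,\qquad(v,T)\mapsto(\gamma_v(0),\gamma_v(T)),$$
is a local diffeomorphism. We may therefore assume that the endpoints form a pair $(x,y)\in\mathcal D$.

Let $c\in\mathcal P(x,y)$ be the corresponding critical point, and take $U$ as in Lemma 7. By density, there are $c_0,c_1\in\mathcal P_0(x,y)$ with
$$c_0\in U,\qquad S_s(c_0)<\inf_{\partial U}S_s,\qquad S_s(c_1)<S_s(c).$$
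Then $c_1\notin U$, so every path from $c_0$ to $c_1$ meets $\partial U$. Hence
$$b_{c_0,c_1}(s)\ge\inf_{\partial U}S_s>\max\{S_s(c_0),S_s(c_1)\},$$
contradicting Lemma 8. ∎

## 4. Minimality under (F) or (S)

Take $s=1$. We use the following consequence of [AMT, Proposition 3.1]. Along each orbit there is an orthonormal frame of $\dot\gamma^\perp$, with uniformly bounded covariant derivative, in which the coordinate vector $y$ of $J^\perp$ satisfies
$$\ddot y+K(t)y=0 \tag{8}$$
for every normal Jacobi field $J$. Here $K(t)$ is the matrix of the magnetic curvature operator. It is symmetric and bounded by a constant $\kappa$.

Normal Jacobi fields with $J(0)=0$ correspond bijectively to solutions with $y(0)=0$, and $|\dot y(0)|=|J'(0)|$. By classical Jacobi theory, absence of conjugate points is equivalent to nonnegativity of the index form
$$I(z)=\int\big(|\dot z|^2-\langle Kz,z\rangle\big)$$
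on $H_0^1$ of every interval of every orbit. In that case $I$ is positive definite on each such space.

Assume now that $1\in\mathcal N$. For $x\in\tilde M$, define $\exp_x(Tv)=\gamma_v(T)$, where $|v|=1$ and $T\ge0$. This map is $C^1$, and its derivative at $0$ is the identity [DPSU, Lemma A.7]. Since there are no conjugate points, it is a local diffeomorphism everywhere.

**Proposition 9.** *Under (F) or (S), the map $\exp_x:T_x\tilde M\to\tilde M$ is a $C^1$ diffeomorphism.*

*Proof.* It suffices to lift every $C^1$ path $c:[0,1]\to\tilde M$ from any given initial preimage, because $\exp_x$ is then a covering of a simply connected manifold.

Let $T(\tau)v(\tau)$ be a lift defined for $0\le\tau<\tau_0$. If $T$ is bounded, the lift has an accumulation point as $\tau\uparrow\tau_0$, and so it extends. It remains to bound $T$. We estimate at parameters where $T\ge2$, and a subscript $\tau$ denotes differentiation in $\tau$.

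Let $J=J^\perp+f\dot\gamma$ be the variation field of the family $\gamma=\gamma_{v(\tau)}$. It vanishes at $t=0$. Normality and the identity $c(\tau)=\gamma_{v(\tau)}(T(\tau))$ give
$$f'=\langle J^\perp,\Omega\dot\gamma\rangle,\qquad c_\tau=J^\perp(T)+\big(f(T)+T_\tau\big)\dot\gamma(T). \tag{9}$$

*Case (F).* By (9),
$$|T_\tau|\le|c_\tau|+\|\Omega\|_\infty\int_0^T|J^\perp|\le\big(1+C\|\Omega\|_\infty T\big)|c_\tau| .$$
Gronwall's inequality bounds $T$.

*Case (S).* We first bound the derivatives of $y$ at the endpoints. For $p=(p_0,p_1)$, let $y_p$ be the solution of (8) with $y_p(0)=p_0$ and $y_p(T)=p_1$. It minimizes $I$ on $[0,T]$ among functions with these boundary values.

Comparing $y_p$ with the piecewise linear function that vanishes on $[1,T-1]$ gives $I(y_p)\le(1+\kappa)|p|^2$. Extending $y_p$ linearly to zero over $[-1,0]$ and $[T,T+1]$, and using nonnegativity on $[-1,T+1]$, gives $I(y_p)\ge-(1+\kappa)|p|^2$.

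The polar form of the quadratic form $p\mapsto I(y_p)$ is
$$(p,p')\mapsto\langle\dot y_p(T),p_1'\rangle-\langle\dot y_p(0),p_0'\rangle .$$
It follows that
$$|\dot y_p(0)|,\ |\dot y_p(T)|\le(1+\kappa)|p|. \tag{10}$$

Put $z(\tau)=\varphi_{T(\tau)}v(\tau)$, a unit vector field along $c$. Its covariant derivative is
$$\nabla_\tau z=(J^\perp)'(T)+f'(T)\,z+\big(f(T)+T_\tau\big)\Omega z .$$
By (9) and (10), we have $|v_\tau|+|z_\tau|\le C|c_\tau|$ in the Sasaki metric, with $C$ independent of $T$.

Lift $\eta$ to $S\tilde M$, and let $G(\tau)$ be its integral along the flow segment from $v(\tau)$ to $z(\tau)$. Since $\iota_Xd\eta=0$, Stokes' theorem gives
$$G_\tau=\eta(z_\tau)-\eta(v_\tau).$$
So $|G_\tau|\le C|c_\tau|$ where $T\ge2$, while $G$ is bounded where $T\le2$. Hence $G$ is bounded. Since $G\ge T\min\eta(X)$, so is $T$. ∎

**End of the proof of Theorem 3.** By Proposition 9, we can define a continuous function $u$ on $\tilde M$ by
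$$u(\exp_x(Tv))=A_1(\gamma_v|_{[0,T]}).$$
Away from $x$, the first variation formula gives $du=\langle\xi,\cdot\rangle+\theta$, where $\xi$ is the unit velocity of the orbit arriving from $x$. Thus $du(w)\le|w|+\theta(w)$ for every tangent vector $w$.

Since $n\ge2$, any curve $c$ from $x$ to $y\neq x$ can be approximated, with converging actions, by curves that do not return to $x$. Integrating along these gives $u(y)\le A_1(c)$. So every orbit segment starting at $x$ is minimizing, and $x$ was arbitrary. ∎

## 5. Proofs of Theorem 1 and the corollaries

**Proof of Theorem 1.** The form $\tilde\sigma$ is exact because $\tilde M=\mathbb R^n$. Suppose that $s\in\mathcal N$, and that either $s\notin Z$ or $s$ satisfies (F) or (S). By Theorem 3, $\mathcal M_s=SM$. By Theorem 2, the system is trivial, contrary to assumption. This proves parts 1 and 3, and it shows that $\mathcal N\subset Z$ is null.

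It remains to show that $\mathcal N$ is compact. If $\sigma=0$, then $s_0=0$, so $\mathcal N=\emptyset$ by part 1. If $g$ is flat and $\sigma\ne0$, then $\mathcal N=\emptyset$ by (1).

In the remaining case, let $\Lambda$ be the set of $\lambda\ge0$ for which $(g,\lambda\sigma)$ has no conjugate points at speed $1$. It is closed, because the index forms of Section 4 depend continuously on $\lambda$ and nonnegativity passes to limits. It is bounded by (1). It does not contain $0$, by the case $\sigma=0$. Hence $\mathcal N=\{1/\lambda:\lambda\in\Lambda\}$ is compact. ∎

**Proof of Corollary 4.** The Randers geodesics are the $1$-orbits of $(g,d\beta)$, up to reparametrization. The two exponential maps differ by a radial diffeomorphism away from the origin, so they have the same conjugate points. Since $\sup|\beta|<1$, we have $s_0<1$, and part 1 of Theorem 1 applies. The converse is immediate. ∎

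**Proof of Corollary 5.** After passing to a finite cover, $\Gamma=\pi_1M$ is solvable. It is torsion-free and has cohomological dimension $n$. Suppose that $s\in\mathcal N$ and $s>s_1>s_0$.

Consider the $L^\infty$ forms $\theta$ on $\tilde M$ with $|\theta|\le s_1$ and $d\theta=\tilde\sigma$ in the sense of distributions. They form a nonempty, convex, weak-$*$ compact, $\Gamma$-invariant set. Since $\Gamma$ is amenable, this set contains a fixed point. The fixed form descends to $M$, where it equals $\theta_0+du$ with $\theta_0$ smooth and $u$ Lipschitz. Smoothing $u$ gives a smooth primitive $\theta$ of $\sigma$ with $|\theta|<s$.

Thus $s|v|+\theta(v)$ is a Finsler metric on $M$. Each nontrivial free homotopy class contains a closed geodesic of this metric, of action at least some uniform constant $a>0$. By Theorem 3, its lifts are minimizing. So for each $h\ne1$ in $\Gamma$ there is a point $x\in\tilde M$ with
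$$ja\le2s\,d(x,h^jx)\qquad\text{for all }j\ge1.$$
The translation numbers $\lim_j|h^j|/j$ in a word metric are therefore bounded away from zero for $h\neq1$.

Conner [Cn] proved that a solvable group of finite virtual cohomological dimension $n$, whose nontorsion elements have translation numbers bounded away from zero, is virtually $\mathbb Z^n$. Theorem 2, applied to the corresponding finite cover, now shows that $(g,\sigma)$ is trivial. So a nontrivial system has no $s\in\mathcal N$ with $s>s_0$.

Finally, let $s\in\mathcal N\setminus Z$. All orbits are minimizing by Theorem 3, so all loops in $\tilde M$ have nonnegative action. This implies $s\ge s_0$, by the description of the critical value in terms of loops [CFP, Section 5.1]. Hence $\mathcal N\subset Z\cup\{s_0\}$ is null. ∎
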